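\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\def\Z{{\bf Z}}\def\F{{\bf F}}\def\C{{\bf C}}\def\Q{{\bf Q}}\def\P{{\bf P}}
\def\A{{\mathbb A}}\def\J{{\mathbb J}}\def\G{{\mathbb G}}\def\cO{{\mathcal O}}
\def\Eu{\mathsf{Eu}}\def\ev{\mathrm{ev}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title{Gushel--Mukai threefolds are not conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no smooth complex Gushel--Mukai threefold $X$ is birationally isomorphic to a conic bundle $Y$ and, more strongly, that $X\times\P^1$ is never birationally isomorphic to $Y\times\P^1$. For the irrational threefolds constructed by Debarre and Mongardi, we also determine the isogeny class of the intermediate Jacobian. It is not the one they conjectured.
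\end{abstract}

\maketitle

\section{Introduction}

A Gushel--Mukai (GM) threefold is a smooth Fano threefold with Picard number~$1$, index~$1$, and degree~$10$. Beauville showed that a general one is irrational (\cite[Theorem~5.6]{bea}), and Hassett and Tschinkel that a very general one is not stably rational (\cite{ht}). Debarre and Mongardi obtained the first explicit irrational examples, namely the threefolds associated with the Klein Lagrangian~$\A$ (\cite[Theorem~5.2]{dm}); others were found in \cite{bw}. Recently, Carazolli, Cavenaghi, Katzarkov, Kontsevich, and Martins proved that $X$ and $X\times\P^1$ are irrational for every ordinary GM threefold $X$ (\cite[Section~5]{cckkm}).

Our main result (Theorem~\ref{main}) replaces $\P^3$ in these last statements by an arbitrary conic bundle: {\em if $X$ is any GM threefold, ordinary or special, and $Y$ is any threefold fibered in rational curves, then $X\times\P^1$ is not birationally isomorphic to $Y\times\P^1$.} In particular, $X$ has no rational fibration in rational curves, nor in del Pezzo surfaces of degree at least~$4$ (Corollary~\ref{mfs}). Smoothness cannot be dropped, since a general nodal GM threefold is birationally a conic bundle (\cite{dim}). The proof also applies to smooth quartic double solids, a case left open in \cite{pro2} (Remark~\ref{qds}).

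We work in the framework of Katzarkov, Kontsevich, Pantev, and Yu (\cite{kkpy}), who extract birational invariants from quantum cohomology by means of Iritani's blow-up theorem (\cite{iri}). We count certain eigenvalues of quantum multiplication by the Euler field, and we show that a GM threefold has one such eigenvalue while a rationally connected conic bundle has none. Two ingredients have close antecedents. The idea of telling an eigenvalue from that of a curve by the exponents of the quantum connection comes from \cite{cai,gx,cckkm}, and the exponents of GM threefolds were computed in \cite{cckkm}. For conic bundles, the local factor of even quantum cohomology that appears in Proposition~\ref{nef} was found by Cavenaghi, Katzarkov, Pomerleano, and Zhang in their work on Shokurov's conjecture (\cite[Theorem~3.1]{ckpz}). We give complete proofs of what we use from these articles, in a form that also locates the odd cohomology. This is what allows the extra factor $\P^1$.

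We then return to the Klein threefolds. Their common intermediate Jacobian $\J$, which is the obstruction to rationality used in \cite{dm}, is isogenous to the tenth power of an elliptic curve. It is conjectured in \cite[Section~5.2]{dm} that this curve has complex multiplication by $\Q(\sqrt{-11})$. We show that it has no complex multiplication and that one may take its $j$-invariant to be $-11^2$ (Theorem~\ref{klein}).

Two natural strengthenings of Theorem~\ref{main} are not proved here. We say nothing about $X\times\P^n$ for $n\ge2$, so we do not obtain stable irrationality. Nor do we treat del Pezzo fibrations of degree at most~$3$.

Section~\ref{s2} defines the invariant. It is computed for GM threefolds in Section~\ref{s3} and for conic bundles in Section~\ref{s4}. Section~\ref{s5} contains the two theorems. The appendix deduces the blow-up formula for the invariant from Iritani's theorem.

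\medskip
\noindent{\bf Notation.} Varieties are complex and irreducible. We write $H(Y)$ for cohomology with complex coefficients, $H^{\ev}(Y)$ for its even part, and $(\ ,\ )$ for the Poincar\'e pairing. Curve classes are taken in $H_2(Y,\Z)$ modulo torsion. A {\em conic bundle} is a projective threefold with a dominant rational map to a surface whose general fiber is an irreducible rational curve.

\section{Quantum cohomology and a birational invariant}\label{s2}

\subsection{Multiplication by the Euler field}
Let $Y$ be a smooth projective variety. Choose a basis $(\phi_i)$ of $\bigoplus_{d\ne1}H^{2d}(Y)$, with $\phi_i\in H^{2d_i}(Y)$ and $\phi_0=1$, and set $t=\sum t_i\phi_i$. Give $t_i$ degree $1-d_i$ and, for an effective curve class $\beta$, give the symbol $Q^\beta$ degree $c_1(Y)\cdot\beta$. Let $R_Y$ be the ring of finite sums of homogeneous series $\sum_\beta f_\beta(t)Q^\beta$, where the $f_\beta$ are polynomials. It is a domain, and we let $\Omega_Y$ be an algebraic closure of its fraction field.

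The genus-$0$ Gromov--Witten invariants define the big quantum product:
$$(\alpha_1\star\alpha_2,\alpha_3)=\sum_{\beta,m}\frac{Q^\beta}{m!}\langle\alpha_1,\alpha_2,\alpha_3,t,\dots,t\rangle_{0,m+3,\beta}.$$
It is an associative supercommutative product on $H(Y)\otimes R_Y$, independent of $t_0$. For an even class $v$, let $C_v$ be the operator $v\star{}$. Set
$$\Eu:=c_1(Y)+\sum(1-d_i)t_i\phi_i,\qquad U:=C_{\Eu},$$
and let $\mu$ be the operator equal to $\frac12(k-\dim Y)$ on $H^k(Y)$. The entries of $U$ from $H^j(Y)$ to $H^k(Y)$ are homogeneous of degree $1+\frac12(j-k)$.

Define derivations by $\partial_{\phi_i}=\partial/\partial t_i$ and, for $D\in H^2(Y)$, by $\partial_D(f(t)Q^\beta)=(D\cdot\beta)f(t)Q^\beta$. We extend $v\mapsto\partial_v$ linearly over the coefficient ring. Flatness of the quantum connection gives
\begin{equation}\label{flat}
\partial_vU=C_v+[C_v,\mu].
\end{equation}

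\subsection{The invariant $\nu$}
Let $u\in\Omega_Y$ be an eigenvalue of $U$, and let $m_0(u)$ and $m_1(u)$ be its algebraic multiplicities on even and odd cohomology. Let $\kappa(u)$ be the dimension of the kernel of the operator
\begin{equation}\label{op}
z^2\partial_z-(U-u)+z(\mu-\tfrac12)
\end{equation}
on $H^{\ev}(Y)\otimes\Omega_Y[z]/(z^3)$. This kernel is the space of solutions $s_0+s_1z+s_2z^2$ of
\begin{equation}\label{sys}
(U-u)s_0=0,\quad (U-u)s_1=(\mu-\tfrac12)s_0,\quad (U-u)s_2=(\mu+\tfrac12)s_1.
\end{equation}
We define
$$\nu(Y):=\#\{u\mid m_0(u)=2,\ m_1(u)=20,\ \kappa(u)\le2\}.$$
This number can be computed over any algebraically closed field containing $R_Y$. The condition on $\kappa$ serves to discard curves of genus~$10$. The next statement is proved in Appendix~\ref{app}.

\begin{prop}\label{blowup}
If $\widetilde Y$ is the blow-up of $Y$ along a smooth subvariety $Z$ of codimension $r\ge2$, then $\nu(\widetilde Y)=\nu(Y)+(r-1)\nu(Z)$.
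\end{prop}

\begin{coro}\label{inv}
{\rm(1)} One has $\nu(Y\times\P^1)=2\nu(Y)$.

{\rm(2)} If $\dim Y\le2$, then $\nu(Y)=0$.

{\rm(3)} In dimension at most $4$, the number $\nu$ is a birational invariant.
\end{coro}

\begin{proof}
(1) Take a point on a plane in $\P^4$. Blowing up the point and then the strict transform of the plane gives the same variety as blowing up the plane and then the curve $\P^1$ over the point. Multiply by $Y$ and apply Proposition~\ref{blowup} to both descriptions:
\begin{multline*}
\nu(Y\times\P^4)+3\nu(Y)+\bigl(\nu(Y\times\P^2)+\nu(Y)\bigr)\\
=\nu(Y\times\P^4)+\nu(Y\times\P^2)+2\nu(Y\times\P^1).
\end{multline*}

(2) Assume first that $K_Y$ is nef. All monomials not involving $t_0$ then have degree $\le0$. So $U-t_0$ strictly raises cohomological degree, and $t_0$ is the only eigenvalue. If $Y$ is a surface, $m_0(t_0)\ge3$ and $\nu(Y)=0$.

In dimension at most $1$, only curves of genus $10$ can have $m_1=20$. For such a curve, with point class $p$, the triples $(p,0,0)$, $(0,p,-\frac1{18})$, and $(0,0,p)$ solve~\eqref{sys}. Hence $\kappa(t_0)\ge3$ and $\nu(Y)=0$.

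By Proposition~\ref{blowup}, $\nu$ is a birational invariant of surfaces. Every surface is birationally isomorphic either to one with nef canonical class or to the product of a curve with $\P^1$, so we conclude by (1).

(3) By weak factorization (\cite[Theorem~0.1.1]{akmw}), two birationally isomorphic smooth projective varieties are connected by blow-ups and blow-downs of smooth projective varieties along smooth centers. Here these centers have dimension at most $2$, and (2) applies.
\end{proof}

\section{The invariant of a GM threefold}\label{s3}

GM threefolds, ordinary and special, form a single deformation family, so they have the same Gromov--Witten invariants. Let $X$ be one of them and set $h:=c_1(X)$. The odd cohomology of $X$ is $H^3(X)$, of dimension~$20$. By Przyjalkowski's computation (\cite{prz1}), the matrix of $C_h$ at $t=0$ and $Q=1$, in the basis $(1,h,h^2,h^3)$ of $H^{\ev}(X)$, is
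$$M=\begin{pmatrix}0&156&3600&33120\\1&10&380&3600\\0&1&10&156\\0&0&1&0\end{pmatrix}.$$
Its characteristic polynomial is $(x+6)^2(x^2-32x-244)$.

\begin{prop}\label{gm}
For every GM threefold $X$, one has $\nu(X)=1$.
\end{prop}

\begin{proof}
We work over the complete local ring $\cO:=\C((Q))[[t]]$, which contains $R_X$. At $t=0$, the matrix of $U$ in the basis $(Q^{-i}h^i)$ is $QM$. By Hensel's lemma, the algebra $H^{\ev}(X)\otimes\cO$ is a product of three factors, of ranks $2$, $1$, $1$, on which $U$ has disjoint spectra. This induces an orthogonal decomposition of $H^3(X)\otimes\cO$.

If one of these odd summands is nonzero, it contains classes $\alpha,\alpha'$ with $(\alpha,\alpha')\ne0$. Then $\alpha\star\alpha'$ is a nonzero element of the corresponding even factor, and its square vanishes by supercommutativity. The factors of rank $1$ are reduced, so all of $H^3(X)$ belongs to the factor of rank~$2$. That factor therefore has a nonzero nilpotent, and $U$ has a single eigenvalue $u$ on it and on $H^3(X)$. Thus $m_0(u)=2$ and $m_1(u)=20$. Being half a trace, $u$ lies in $\cO$, and it specializes to $-6Q$.

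By semicontinuity, it is enough to show that~\eqref{sys} has at most $2$ independent solutions at $t=0$. After rescaling the $s_i$, we may replace $U-u$ by $M+6$. The kernel of $M+6$ is spanned by $v=(-360,-60,-6,1)$, and its image is the kernel of the linear form
$$\lambda(x)=x_0-6x_1-60x_2-360x_3.$$
Suppose $s_0=v$. Then $(\mu-\frac12)s_0=(720,60,0,1)$, so $s_1=(-64,-16,1,0)+cv$ for some scalar $c$, and
$$(\mu+\tfrac12)s_1=(64,0,1,0)+c\,(360,0,-6,2).$$
The form $\lambda$ takes the value $4$ on this vector, so $s_2$ does not exist. Hence every solution has $s_0=0$. Then $s_1$ is a multiple of $v$, and it determines $s_2$ up to a multiple of $v$. This gives $\kappa(u)\le2$.
\end{proof}

\section{Conic bundles}\label{s4}

\subsection{Standard models}
Every conic bundle is birationally isomorphic to a {\em standard} one (\cite[Theorem~1.13]{sar}). This is a flat morphism $\pi\colon Y\to S$ of smooth projective varieties whose fibers are plane conics, with $\rho(Y)=\rho(S)+1$. Its discriminant curve $\Delta\subset S$ has only nodes. The components of the singular fibers define a connected double cover of the normalization of each component of $\Delta$, branched exactly over the nodes of $\Delta$. These covers are the residues of the Brauer class of the generic fiber.

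If $S$ is rational, every nodal curve equipped with such covers comes from a standard conic bundle; moreover, $Y$ is rationally connected and $b_3(Y)=2p_a(\Delta)-2$. For all these facts, see \cite[Section~3]{pro1}. The following reduction goes back to \cite{isk}.

\begin{lemm}\label{red}
A rationally connected conic bundle is either rational, or birationally isomorphic to a standard conic bundle $Y\to S$ over a rational surface such that $b_3(Y)\le10$ or $2K_S+\Delta$ is nef.
\end{lemm}

\begin{proof}
Choose a standard model with $\rho(S)$ minimal. The surface $S$ is rational. If $2K_S+\Delta$ is not nef, the klt pair $(S,\frac12\Delta)$ has an extremal contraction.

If this contraction maps $S$ to a point, then $S=\P^2$ and $\deg\Delta\le5$, so $b_3(Y)\le10$.

If it maps $S$ to $\P^1$, its general fiber is a rational curve that meets $\Delta$ in at most $3$ points. The generic fiber of $Y\to\P^1$ is then a geometrically rational surface with $K^2\ge5$ over $\C(\P^1)$. Such a surface has a rational point and is rational (\cite{isk}, \cite[Section~5]{pro1}). Hence $Y$ is rational.

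Otherwise, it contracts a curve $B$ with $B^2<0$ and $(2K_S+\Delta)\cdot B<0$. If $B\not\subset\Delta$, then $B$ is a $(-1)$-curve and $\Delta\cdot B\le1$. If $B\subset\Delta$, set $m:=(\Delta-B)\cdot B$. The inequality
$$4p_a(B)-4-B^2+m<0$$
gives $B\simeq\P^1$. The number $m$ of branch points on $B$ is then even and positive, so $m=2$ and $B^2=-1$. In both cases, contracting $B$ gives a smooth surface $S'$ on which the image of $\Delta$ is nodal, with covers branched exactly over its nodes. These data come from a standard conic bundle over $S'$. Since $S'$ has trivial Brauer group, its generic fiber is isomorphic to that of $\pi$. This contradicts minimality.
\end{proof}

\subsection{The vertical quantum product}\label{vert}
In this subsection, $\pi\colon Y\to S$ is a standard conic bundle over a rational surface, with $\Delta\ne\varnothing$. The odd cohomology of $Y$ is $H^3(Y)=H^{2,1}\oplus H^{1,2}$. We view $H(S)$ as a subring of $H(Y)$, denote by $p$ the class of a point of $S$, and set $\xi:=-K_Y+K_S$.

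Since $\pi_*\xi=2$ and $b_2(Y)=b_2(S)+1$, the $H(S)$-module $H^{\ev}(Y)$ is free with basis $(1,\xi)$. Restricting over general very ample curves of $S$ gives $\pi_*(\xi^2)=-\Delta$. Hence
\begin{equation}\label{cup}
\xi^2=-\tfrac12\Delta\,\xi+cp\qquad\text{for some }c\in\Q.
\end{equation}

A curve class $\beta$ is determined by $\xi\cdot\beta$ and $\pi_*\beta$, and we write $Q^\beta=q^{\xi\cdot\beta}T^{\pi_*\beta}$. Fix an ample class $L$ on $S$ such that $\xi+L$ is ample. For effective $\beta$, the exponent of $q$ is at least $-L\cdot\pi_*\beta$. Take $p$ as one of the $\phi_i$, call its coordinate $y$, and let $t'$ denote the other coordinates. Set
$$\cO:=\C((q))[[t']],\qquad \widehat R:=\cO[y][[T]].$$
The elements of $\widehat R$ are series $\sum f_\gamma T^\gamma$ indexed by the effective classes of $S$, with $f_\gamma\in\cO[y]$. Both $R_Y$ and $\widehat R$ lie in the domain $\cO[[y]][[T]]$. Reducing {\em modulo $T$} means discarding the terms with $\gamma\ne0$, and we write $\circ$ for the product $\star$ modulo $T$.

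\begin{lemm}\label{poly}
The product $\star$ is defined over $\widehat R$. The product $\circ$ is defined over $\cO$, and $\alpha\circ{}$ is the cup product with $\alpha$ for all $\alpha\in H(S)$.
\end{lemm}

\begin{proof}
Consider an invariant of class $\beta$ with $m$ insertions equal to $p$, and assume $\gamma:=\pi_*\beta\ne0$. The images in $S$ of these $m$ marked points lie on a member of $|\gamma|$. So the evaluation map to $S^m$ has image of dimension at most $m+\dim|\gamma|$, and the invariant vanishes for $m>\dim|\gamma|$.

Assume now $\pi_*\beta=0$ and $\beta\ne0$. The spaces of stable maps of class $\beta$ then map to $S$, compatibly with forgetting marked points. If one insertion belongs to $H(S)$, the integrand is pulled back by the map that forgets the corresponding point, so the invariant vanishes. Finally, the class $\beta=0$ contributes only the cup product.
\end{proof}

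\begin{lemm}\label{idem}
There is an idempotent $e$ in $(H^{\ev}(Y)\otimes\widehat R,\star)$ with the following properties.

{\rm(1)} Modulo $T$, the map $\alpha\mapsto e\circ\alpha$ is an isomorphism from $H(S)\otimes\cO$ onto $e\circ(H^{\ev}(Y)\otimes\cO)$.

{\rm(2)} Modulo $T$ and $t'$, one has $e\circ c_1(Y)=e\circ\bigl(-2q-K_S-\frac12\Delta-\frac c{4q}p\bigr)$.

{\rm(3)} The element $e$ acts as the identity on $H^3(Y)$.
\end{lemm}

\begin{proof}
We first work modulo $T$ and $t'$. The curve classes involved are the multiples of the class $\ell$ of a line in a singular fiber, and $\xi\cdot\ell=1$. The space of these lines is finite over $\Delta$, so it has the expected dimension~$1$. It is generically reduced, because a line over a smooth point of $\Delta$ has normal bundle $\cO_{\P^1}\oplus\cO_{\P^1}(-1)$. Its virtual class is therefore its fundamental class.

The lines sweep out the divisor $\pi^*\Delta$. Through a general point of $Y$ passes exactly one curve of class $2\ell$, a smooth fiber. Hence
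$$\xi\circ\xi=\xi^2+q\Delta+4q^2.$$
By~\eqref{cup}, this can be written
$$(\xi+\tfrac14\Delta)\circ(\xi+\tfrac14\Delta)=\eta^2,\qquad \eta:=2q+\tfrac14\Delta+\tfrac c{4q}p.$$
As $\eta$ is invertible, the even algebra is the product of two copies of $H(S)\otimes\C((q))$, on which $\xi=-\frac14\Delta\pm\eta$. Let $e$ be the idempotent for the minus sign. It satisfies (2).

For degree reasons, $H^{>0}(S)$ acts by $0$ on $H^3(Y)$, and $\xi$ acts by $q\Theta$, where $\Theta$ is the endomorphism of Hodge structures defined by the lines. The relation above gives $\Theta^2=4$. Let $C$ be the normalization of the curve of lines and let $\Phi\colon H^3(Y)\to H^1(C)$ be induced by the universal line. Then
$$(\Theta\alpha,\alpha')=\int_C\Phi(\alpha)\wedge\Phi(\alpha').$$
For nonzero $\alpha\in H^{2,1}$, the class $\Phi(\alpha)$ has type $(1,0)$, so $i(\Theta\alpha,\bar\alpha)\ge0$. On the other hand, $\alpha$ is primitive, so the Hodge--Riemann relations give $i(\alpha,\bar\alpha)<0$. Thus $2$ is not an eigenvalue of $\Theta$ on $H^{2,1}$, nor on its conjugate. Therefore $\Theta=-2$, and $e$ acts as the identity on $H^3(Y)$.

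By Hensel's lemma, $e$ lifts to an idempotent over $\cO$, and then over $\widehat R$. The rank of a projector is its trace, so it is unchanged by lifting. This gives (3) and, with Nakayama's lemma, (1).
\end{proof}

\subsection{The invariant of a conic bundle}
We now show that the factor defined by $e$ carries a single eigenvalue when $2K_S+\Delta$ is nef (compare with \cite[Theorem~3.1]{ckpz}).

\begin{prop}\label{nef}
Let $Y\to S$ be a standard conic bundle over a rational surface, with $2K_S+\Delta$ nef. There is an eigenvalue $u$ of $U$ such that $m_0(u)\ge b_2(S)+2$ and $m_1(u)=b_3(Y)$.
\end{prop}

\begin{proof}
Since $K_S$ is not nef, $\Delta$ is nonempty and Section~\ref{vert} applies. The projector $\Pi:=C_e$ has rank $n:=b_2(S)+2$ on $H^{\ev}(Y)\otimes\widehat R$. Taking traces on this module, set
$$u:=\tfrac1n\Tr(\Pi U),\qquad f_k:=\Tr\bigl(\Pi(U-u)^k\bigr)\in\widehat R\qquad(k\ge1).$$
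It suffices to prove that all $f_k$ vanish. Indeed, the element $e\star(\Eu-u)$ is then nilpotent, so $U-u$ is nilpotent on the image of $\Pi$ and, by Lemma~\ref{idem}(3), on $H^3(Y)$.

Let $v\in H^{\ev}(Y)\otimes\widehat R$ and differentiate these traces using~\eqref{flat}. The operator $\partial_v\Pi$ exchanges the kernel and the image of $\Pi$, so it contributes nothing. Neither does $[C_v,\mu]$, because $C_v$ commutes with $\Pi$ and $U$. We obtain
$$\partial_vu=\tfrac1n\Tr(\Pi C_v),\qquad
\partial_vf_k=k\Tr\bigl(\Pi(U-u)^{k-1}(C_v-\partial_vu)\bigr).$$
Hence $\partial_vf_k$ depends only on $e\star v$. It vanishes for $v=1$ and equals $kf_k$ for $v=\Eu$.

The class $\Eu+yp$ has coefficients in $\cO$. By Lemma~\ref{idem}(1), we can therefore write
$$e\star\Eu=e\star\bigl(g+D+(g'-y)p+w\bigr),$$
where $g,g'\in\cO$, where $D\in H^2(S)\otimes\cO$, and where $w$ vanishes modulo $T$. By Lemma~\ref{idem}(2), $D$ specializes to $-K_S-\frac12\Delta$ at $t'=0$. We get
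\begin{equation}\label{euler}
kf_k=\partial_Df_k+(g'-y)\frac{\partial f_k}{\partial y}+\partial_wf_k.
\end{equation}

Suppose $f_k\ne0$. Among the classes $\gamma$ such that $T^\gamma$ occurs in $f_k$, choose one (possibly $0$) with $L\cdot\gamma$ minimal. Its coefficient is a nonzero polynomial in $y$, say of degree $m$. By minimality, $T^\gamma$ does not occur in $\partial_wf_k$. Comparing the coefficients of $y^mT^\gamma$ in~\eqref{euler} gives $k=D\cdot\gamma-m$ in the domain $\cO$. At $t'=0$, this reads
$$0<k+m=-(K_S+\tfrac12\Delta)\cdot\gamma,$$
which contradicts nefness.
\end{proof}

\begin{coro}\label{cb}
If $Y$ is a smooth rationally connected conic bundle, then $\nu(Y)=0$.
\end{coro}

\begin{proof}
By Corollary~\ref{inv}(3) and Lemma~\ref{red}, we may assume that $Y=\P^3$, that $b_3(Y)\le10$, or that Proposition~\ref{nef} applies. In the first two cases, no eigenvalue has $m_1=20$. In the last case, an eigenvalue with $m_1\ne0$ has $m_0\ge3$.
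\end{proof}

\section{Birational geometry of GM threefolds}\label{s5}

\subsection{Nonexistence of conic bundle structures}

\begin{theo}\label{main}
Let $X$ be any smooth GM threefold and let $Y$ be any conic bundle. Then $X\times\P^1$ and $Y\times\P^1$ are not birationally isomorphic. In particular, $X$ is not birationally isomorphic to a conic bundle.
\end{theo}

\begin{proof}
We may assume that $Y$ is smooth. If the two fourfolds are birationally isomorphic, $Y$ is rationally connected and Corollary~\ref{inv} gives
$$2\nu(X)=\nu(X\times\P^1)=\nu(Y\times\P^1)=2\nu(Y).$$
But $\nu(X)=1$ by Proposition~\ref{gm}, and $\nu(Y)=0$ by Corollary~\ref{cb}.
\end{proof}

The case $Y=\P^3$ contains the irrationality results for GM threefolds of \cite{dm,bw,cckkm}.

\begin{coro}\label{mfs}
A Mori fiber space birationally isomorphic to a smooth GM threefold is either a Fano threefold of Picard number $1$ or a fibration over $\P^1$ in del Pezzo surfaces of degree at most $3$.
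\end{coro}

\begin{proof}
The base is rationally connected, and by the theorem it is not a surface. Over $\C(\P^1)$, a del Pezzo surface of degree at least $5$ is rational. One of degree $4$ has a rational point outside its lines, whose blow-up is a cubic surface with a line, hence has a pencil of conics. The theorem excludes both cases.
\end{proof}

\begin{rema}\label{qds}
The theorem and its corollary also hold for smooth quartic double solids. Here again $b_3=20$. The matrix of quantum multiplication by the ample generator $\frac12c_1$ is (\cite{prz2})
$$\begin{pmatrix}0&12&0&144\\1&0&40&0\\0&1&0&12\\0&0&1&0\end{pmatrix},$$
with characteristic polynomial $x^2(x^2-64)$. After adjoining $Q^{1/2}$, the proof of Proposition~\ref{gm} applies to the eigenvalue $0$. One has $v=(0,-12,0,1)$, $\lambda(x)=x_0-12x_2$, and $s_1=(-28,0,1,0)+cv$, so that $\lambda((\mu+\frac12)s_1)=16\ne0$.
\end{rema}

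\subsection{The intermediate Jacobian of the Klein threefolds}
We recall what we need from \cite[Sections~3.1, 4.2, 5, and Appendix~B]{dm}. The Lagrangian $\A$ is defined over $\Q$. So is the smooth fivefold $X^5$ cut out in $\Gr(2,5)$ by
$$x_{12}x_{13}+x_{23}x_{24}+x_{34}x_{35}-x_{45}x_{14}+x_{15}x_{25}=0.$$
Its automorphism group is $\G=\PSL(2,\F_{11})$. This group contains the cyclic permutation $a$ of the five basis vectors and the element $c=\mathrm{diag}(\zeta,\zeta^4,\zeta^5,\zeta^9,\zeta^3)$, where $\zeta=e^{2\pi i/11}$. The fixed points of $c$ on $X^5$ are the ten Pl\"ucker coordinate points, which $a$ permutes freely.

The abelian variety $\J$ is the Albanese variety of a surface canonically attached to $\A$, and $\G$ acts on it. Its tangent representation $V$ is irreducible of dimension $10$ and defined over $\Q$, with character $-2$ on elements of order $2$ and $1$ on elements of order $3$. The variety $\J$ is isogenous to the tenth power of an elliptic curve. Finally, an algebraic correspondence induces a $\G$-equivariant isomorphism $H^1(\J,\Q)\simeq H^5(X^5,\Q)(2)$ (see also \cite{dk}).

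\begin{theo}\label{klein}
The abelian variety $\J$ is isogenous to the tenth power of the elliptic curve with $j$-invariant $-11^2$, which has no complex multiplication.
\end{theo}

\begin{proof}
The normalizers of the $2$-Sylow subgroups of $\G$ are conjugate and isomorphic to $\mathfrak A_4$. Each fixes a subspace of $V$ of dimension $(10-6+8)/12=1$, hence defines an elliptic curve $E\subset\J$. As $\A$ is defined over $\Q$, the isomorphism class of $E$ is invariant under $\Aut(\C)$, so we may choose a model of $E$ over $\Q$. The variety $\J$ is isogenous to $E^{10}$.

{\em A Galois representation.} Set $F:=\Q(\sqrt{-11})$ and $\Gamma:=\Gal(\bar\Q/F)$. The cyclotomic character $\chi$ modulo $11$ maps $\Gamma$ onto the squares of $\F_{11}^\times$, and $\langle a\rangle$ acts on $\langle c\rangle$ through the same group. So there is a unique morphism $\psi\colon\Gamma\to\langle a\rangle$ such that $\psi(\sigma)\sigma$ commutes with $c$ for all $\sigma\in\Gamma$, and it has the same kernel as $\chi|_\Gamma$.

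The element $\psi(\sigma)\sigma$ also commutes with $a$. It therefore centralizes $\G$, because $\langle a,c\rangle$ has trivial centralizer in $\Aut(\G)=\PGL(2,\F_{11})$. Twisting by $\psi$ thus gives an $F$-form $X'$ of $X^5$ on which all of $\G$ is defined over $F$. We can write
$$H^5(X'_{\bar\Q},\Q_{11})(2)=V\otimes W,$$
where $W$ is a $2$-dimensional representation of $\Gamma$. By Poincar\'e duality, $W$ has the same determinant as $H^1(E):=H^1(E_{\bar\Q},\Q_{11})$. Classes of algebraic correspondences between $E$ and $X^5$ are defined over a number field, so $W$ and $H^1(E)$ are isomorphic on an open subgroup of $\Gamma$.

{\em A congruence.} Let $p$ be a large prime that splits in $F$, so that $p^5\equiv1\pmod{11}$. Let $w_p$ be the trace on $W$ of a geometric Frobenius above $p$. By the Lefschetz theorems, the cohomology of $X^5$ outside degree $5$ comes from the Grassmannian, and
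$$\#X'(\F_p)=1+p+2p^2+2p^3+p^4+p^5-10p^2w_p.$$
In particular, $w_p\in\Q$. Modulo $11$, the left side is the number of rational fixed points of $c$. This is $10$ if $p\equiv1\pmod{11}$ and $0$ otherwise. In both cases, we get
\begin{equation}\label{cong}
w_p\equiv p^2+p^{-1}\pmod{11}.
\end{equation}

{\em There is no complex multiplication.} Up to roots of unity, the roots of $x^2-w_px+p$ are the Frobenius eigenvalues of $E$ at $p$. So $w_p$ is an integer and $|w_p|\le2\sqrt p$. It is nonzero by~\eqref{cong}, since $-1$ is not a square modulo $11$. Hence $E$ has ordinary reduction at $p$, with endomorphism algebra $\Q(\sqrt{w_p^2-4p})$.

Suppose that $E$ has complex multiplication. All large primes that split in $F$ then split in its field of multiplications, so that field is $F$. Therefore $11$ divides $w_p^2-4p$. But $w_p^2-4p\equiv(p^2-p^{-1})^2$ is nonzero modulo $11$ when $p\not\equiv1\pmod{11}$, a contradiction.

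{\em An isogeny of degree $11$.} By Serre's open image theorem, $H^1(E)$ is absolutely irreducible on every open subgroup of $\Gamma$. Hence $W\simeq H^1(E)\otimes\delta$ for a character $\delta$ of $\Gamma$, and comparing determinants gives $\delta^2=1$. By~\eqref{cong} and the Chebotarev and Brauer--Nesbitt theorems, the semisimplification of the $\Gamma$-module $E[11]$ is $\delta\chi^2\oplus\delta\chi^{-1}$.

The squares of these two characters are distinct and invariant under $\Gal(F/\Q)$. So the characters are neither equal nor conjugate, and a $\Gamma$-stable line in $E[11]$ is stable under $\Gal(\bar\Q/\Q)$. Thus $E$ defines a noncuspidal rational point of $X_0(11)$. There are three such points (\cite{ant}). One has $j=-2^{15}$ and complex multiplication. The other two have $j=-11^2$ and $j=-11\cdot131^3$, and the corresponding curves are isogenous. This proves the theorem.
\end{proof}

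\appendix
\section{Blow-ups}\label{app}

Let $\varphi\colon\widetilde Y\to Y$ be the blow-up along a smooth subvariety $\iota\colon Z\hookrightarrow Y$ of codimension $r\ge2$, with exceptional divisor $D$. Let $A:=\C((q^{-1/(2r-2)}))[[Q]]$, where $Q$ is the Novikov variable of $Y$ and $q$ has degree $r-1$. Map the Novikov monomials of $\widetilde Y$ and $Z$ to $A$ by
$$Q_{\widetilde Y}^\beta\mapsto Q^{\varphi_*\beta}q^{-D\cdot\beta},\qquad Q_Z^\beta\mapsto Q^{\iota_*\beta}q^{-c_1(N_{Z/Y})\cdot\beta/(r-1)}.$$
By the divisor equation, the operator $U$ at an even parameter $\tau^{(2)}+t$, with $\tau^{(2)}\in H^2$, is obtained from that of Section~\ref{s2} by replacing $Q^\beta$ with $Q^\beta e^{\tau^{(2)}\cdot\beta}$. With all odd parameters set to $0$, Iritani's theorem gives the following (\cite[Theorems~1.1 and~5.18]{iri}; see also \cite{iri2}).

\begin{theo}[Iritani]
There is a homogeneous, invertible, formal change of variables $\tilde\tau\mapsto(\tau_0,\dots,\tau_{r-1})$, defined over $A$, from $H^{\ev}(\widetilde Y)$ to $H^{\ev}(Y)\oplus H^{\ev}(Z)^{\oplus(r-1)}$. Over $A[[\tilde\tau]][[z]]$, there is a parity-preserving isomorphism $\Psi$ from $H(\widetilde Y)$ to $H(Y)\oplus H(Z)^{\oplus(r-1)}$ that takes the operator $z\partial_z-z^{-1}U+\mu$ at $\tilde\tau$ to the direct sum of the corresponding operators at $\tau_0,\dots,\tau_{r-1}$.
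\end{theo}

\begin{proof}[Proof of Proposition~\ref{blowup}]
We first check that these substitutions embed $R_{\widetilde Y}$, $R_Y$, and each copy of $R_Z$ into the domain $A[[\tilde\tau]]$.

In a homogeneous element of $R_{\widetilde Y}$, a monomial $t^IQ_{\widetilde Y}^\beta$ is determined by $I$ and $\varphi_*\beta$, so the substitution is well defined. It is injective because distinct monomials remain distinct at $\tilde\tau^{(2)}=0$.

Write $\tau_j=\tau_j^\circ+x_j$, where $\tau_j^\circ$ is the value at $\tilde\tau=0$. The components of the $x_j$ form a system of formal coordinates of $A[[\tilde\tau]]$ over $A$. By homogeneity, the $H^2$-component of $\tau_j^\circ$ is constant modulo $Q$, so its exponentials are units of $A$.

Let $f=\sum f_\beta Q_Z^\beta$ be a nonzero element of $R_Z$, and fix an ample class on $Y$. The part of lowest ample degree of the image of $f$ under the $j$th substitution is a finite sum
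$$\sum c_\beta\,e^{x_j^{(2)}\cdot\beta}f_\beta(t^\circ+x_j').$$
Here the $c_\beta$ are nonzero elements of $A$, the $f_\beta$ are nonzero polynomials, and $x'_j$ and $t^\circ$ are the components of $x_j$ and $\tau_j^\circ|_{Q=0}$ outside $H^2(Z)$. Exponentials of distinct linear forms are linearly independent, so this sum is nonzero. The same argument applies to $R_Y$.

We may therefore compute all the invariants in an algebraic closure of the fraction field of $A[[\tilde\tau]]$. Let $x_{j,0}$ be the $H^0$-component of $x_j$. On the $j$th summand, $U-x_{j,0}$ is independent of $x_{j,0}$; on the other summands, $U$ itself is. So the derivation $\partial/\partial x_{j,0}$ takes the value $1$ on the eigenvalues of the $j$th summand and $0$ on the others. Distinct summands thus have disjoint spectra.

The isomorphism $\Psi$ intertwines the operators~\eqref{op}, and its reduction modulo $z$ intertwines the operators $U$. On a summand where $u$ is not an eigenvalue, the operator~\eqref{op} is injective modulo $z^3$. Hence each eigenvalue for $\widetilde Y$ comes from exactly one summand, with the same $m_0$, $m_1$, and $\kappa$. The proposition follows.
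\end{proof}

\end{document}
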